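\documentclass[11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S}
\newcommand{\LL}{\mathcal L}
\newcommand{\D}{\mathsf D}
\newcommand{\PP}{\mathsf P}
\newcommand{\HH}{\mathrm H}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\No}{\nabla_{\!\omega}}
\newcommand{\Do}{\Delta_\omega}

\title{Rigidity up to the Felli-Schneider curve in subcritical Caffarelli-Kohn-Nirenberg inequalities with independent exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the equation $-\dv(|x|^{-\beta}\nabla w)=|x|^{-\gamma}(w^q-w^r)$ has exactly one ground state if and only if the weights satisfy the Felli-Schneider condition. This holds in every dimension $d\ge2$ for all subcritical exponents $1\le r<q$, with no assumption of minimality or of finite energy. If $d\ge3$, it holds as soon as $0<r<q$ and $q\ge1/2$, which includes compactly supported solutions. The rigidity theorem of Dolbeault, Esteban, Loss and Muratori is the case $q=2r-1$, in which the radial solution is explicit. We regard the non-explicit radial solution as the Barenblatt profile of a nonlinear diffusion with a variable exponent, and show that this exponent stays in the range where the \emph{carr\'e du champ} method reaches the Felli-Schneider curve. The proof applies to a class of general nonlinearities.
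\end{abstract}

\section{Subcritical Caffarelli-Kohn-Nirenberg inequalities with two exponents}\label{Sec:Intro}

Let us write $\|w\|_{q,\gamma}:=\big(\int_{\R^d}|w|^q\,|x|^{-\gamma}\,dx\big)^{1/q}$ and consider the \emph{Caffarelli-Kohn-Nirenberg inequalities}
\begin{equation}\label{CKN}
\|w\|_{q+1,\gamma}\le\mathsf C\,\|\nabla w\|_{2,\beta}^\vartheta\,\|w\|_{r+1,\gamma}^{1-\vartheta}\quad\forall\,w\in\HH\,.
\end{equation}
Here $\mathsf C$ is the best constant and $\HH$ is the completion of $C_c^\infty(\R^d\setminus\{0\})$ for the norm $\|\nabla w\|_{2,\beta}+\|w\|_{r+1,\gamma}$. The weights satisfy
\begin{equation}\label{weights}
d\ge2\,,\quad\gamma<d\,,\quad\gamma-2<\beta<\frac{d-2}d\,\gamma\,,
\end{equation}
and the exponents are \emph{subcritical}:
\begin{equation}\label{exponents}
0<r<q<2\,p_\star-1\,,\quad p_\star:=\frac{d-\gamma}{d-\beta-2}\,,\quad\frac1{q+1}=\frac\vartheta{2\,p_\star}+\frac{1-\vartheta}{r+1}\,.
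\end{equation}
Inequality~\eqref{CKN} follows from H\"older's inequality and from the \emph{critical} inequality $\|w\|_{2p_\star,\gamma}\le C\,\|\nabla w\|_{2,\beta}$ of~\cite{CKN}. After a dilation and a multiplication by a constant, a nonnegative extremal function solves
\begin{equation}\label{EL}
-\dv\big(|x|^{-\beta}\,\nabla w\big)=|x|^{-\gamma}\,(w^q-w^r)\quad\mbox{in}\quad\R^d\setminus\{0\}\,.
\end{equation}
We call \emph{ground state} any bounded solution $w\in C^2(\R^d\setminus\{0\})$ such that
\[
w\ge0\,,\quad w\not\equiv0\quad\mbox{and}\quad\limsup_{|x|\to\infty}w(x)<1\,.
\]
No minimality and no integrability are required. The last inequality has to be strict because of the solution $w\equiv1$. All nontrivial nonnegative solutions in $\HH$ are ground states: see Lemma~\ref{Lem:basic}.

On the line $(r,q)=(p,2p-1)$ with $p>1$, which was singled out by M.~Del Pino and J.~Dolbeault in~\cite{DPD}, equation~\eqref{EL} has an explicit radial solution. J.~Dolbeault, M.J.~Esteban, M.~Loss and M.~Muratori proved in~\cite[Theorem~1.2]{DELM} that it is the only positive solution in $\HH$ under the \emph{Felli-Schneider condition}
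\begin{equation}\label{FS}
\gamma\ge0\,,\quad\mbox{or}\quad\gamma<0\quad\mbox{and}\quad\beta\le\beta_{\rm FS}(\gamma):=d-2-\sqrt{(d-\gamma)^2-4\,(d-1)}\,.
\end{equation}
This condition is sharp according to~\cite{BDMN}. Our main result removes the relation between the two exponents. We only ask that
\begin{equation}\label{range}
r\ge1\quad\mbox{if}\quad d=2\,,\qquad q\ge\tfrac12\quad\mbox{if}\quad d\ge3\,.
\end{equation}

\begin{theorem}\label{Thm:Main}
Assume~\eqref{weights},~\eqref{exponents} and~\eqref{range}. If~\eqref{FS} holds, then~\eqref{EL} has exactly one ground state $w_\star$, and $w_\star$ is radial. If~\eqref{FS} fails, then~\eqref{EL} has both radial and non-radial ground states.
\end{theorem}

\begin{corollary}\label{Cor:Main}
Assume~\eqref{weights},~\eqref{exponents} and~\eqref{range}. If~\eqref{FS} holds, the extremal functions for~\eqref{CKN} are the functions $c\,w_\star(\lambda\,\cdot)$ with $c\ne0$ and $\lambda>0$. Otherwise extremal functions exist and none of them is radial.
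\end{corollary}

In every dimension, Theorem~\ref{Thm:Main} covers the triangle $1\le r<q<2\,p_\star-1$. These are all the exponents $0<r<q$ for which~\eqref{EL} has a positive solution of finite energy. Indeed, Pohozaev's identity excludes $q\ge2\,p_\star-1$, and ground states have bounded support if $r<1$. When $d\ge3$, the theorem also covers the second family of~\cite{DPD}, namely $(r,q)=(2p-1,p)$ with $1/2<p<1$.

Let us compare with what is known. Without weights, symmetry follows from the moving plane method~\cite{GNN}, and uniqueness among radial solutions is a separate theorem~\cite{Kwong,PS,ST}. With weights, the threshold~\eqref{FS} was found in the critical case by V.~Felli and M.~Schneider~\cite{FS}, and rigidity up to it was proved in~\cite{DEL}. See~\cite{CP,CMR1} for critical solutions without an energy assumption, and~\cite{CMR2} for the line $q=2r-1$ on manifolds. Recently S.~Fan, G.-D.~Li and J.~Zhang~\cite{FLZ} proved the relevant weighted isoperimetric inequality up to the Felli-Schneider curve for $d\ge3$, the planar case being due to McGillivray (see the references in~\cite{FLZ}). The resulting P\'olya-Szeg\H o inequality gives another route to the radial symmetry of the extremal functions in Corollary~\ref{Cor:Main}. It says nothing about solutions which are not minimizers. To our knowledge, rigidity for~\eqref{EL} in the whole range~\eqref{FS} was not known for any pair $1\le r<q$ with $q\ne2r-1$, not even for $w^q-w$.

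\medskip As in~\cite{DELM}, we work in an artificial dimension. Let
\[
\alpha:=1+\frac{\beta-\gamma}2>0\,,\quad n:=\frac{d-\gamma}\alpha>d\,,\quad w(x)=u(s,\omega)\quad\mbox{with}\quad s=\frac{|x|^\alpha}\alpha\,,\quad\omega=\frac x{|x|}\,,
\]
and
\[
d\mu:=s^{n-1}\,ds\,d\omega\,,\quad\D u:=\Big(\partial_su,\frac{\No u}{\alpha\,s}\Big)\,,\quad\LL u:=\dv_\mu\D u=\partial_s^2u+\frac{n-1}s\,\partial_su+\frac{\Do u}{\alpha^2s^2}\,,
\]
where $-\dv_\mu$ is the adjoint of $\D$ in $\mathrm L^2(d\mu)$. Up to constant factors, the norms in~\eqref{CKN} become the norms of $u$ and $\D u$ with respect to $d\mu$. Moreover $p_\star=n/(n-2)$, and~\eqref{FS} is equivalent to
\begin{equation}\label{FS1}
\alpha^2\le\frac{d-1}{n-1}\,.
\end{equation}
Equation~\eqref{EL} is the case $f(u)=u^q-u^r$ of
\begin{equation}\label{Eq}
-\,\LL u=f(u)\,,
\end{equation}
for which ground states are defined in the same way. Let
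\[
F(u):=\int_0^uf(\sigma)\,d\sigma\quad\mbox{and}\quad\Theta(u):=\frac{F(u)}{f(u)}-\frac{n-2}{2\,n}\,u\,.
\]
We consider nonlinearities $f\in C([0,\infty))\cap C^\infty((0,\infty))$ with the following properties, where $(\cdot)_+$ denotes the positive part.
\begin{enumerate}
\item[(F1)] $f(0)=0$, $f<0$ on $(0,1)$, $f>0$ on $(1,\infty)$, and $\big(\sqrt u\,f'(u)\big)_+$ is nondecreasing.
\item[(F2)] $\Theta$ is nondecreasing on $(0,1)$ and $\Theta_+$ is nondecreasing on $(1,\infty)$.
\item[(F3)] One of the following two conditions holds:
\begin{enumerate}
\item[(a)] $f\in C^1([0,\infty))$ and, if $d=2$, $\big(u\,f''(u)\big)_+$ is nondecreasing;
\item[(b)] $d\ge3$ and, for some $r\in(0,1)$, $u^{1-r}f'(u)$ has a finite negative limit as $u\to0$.
\end{enumerate}
\end{enumerate}

\begin{theorem}\label{Thm:General}
Assume that $n>d\ge2$ and that~\eqref{FS1} and {\rm(F1)--(F3)} hold. If~\eqref{Eq} has a radial ground state, then it has no other ground state.
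\end{theorem}

The bound~\eqref{FS1} lies beyond the range of nonnegative curvature. The $n$-Bakry-Emery Ricci tensor of $\LL$ is negative in the angular directions as soon as $\alpha^2>(d-2)/(n-2)$, hence always if $d=2$. In~\cite{DEL,DELM} this is compensated by an integration on spheres against a power of the solution. Here the power is replaced by a non-explicit function, and the compensation requires this function to be convex enough. Our main task is to derive such a convexity from the equation. This is also the origin of~\eqref{range}. We do not know whether rigidity holds when~\eqref{range} fails, nor whether~\eqref{FS1} implies the symmetry of ground states for an arbitrary~$f$.

Several ingredients are borrowed. The \emph{carr\'e du champ} method for general nonlinear diffusions is developed in~\cite{CJMTU}, under the convexity condition of R.~McCann~\cite{McCann}. A link between Gagliardo-Nirenberg inequalities with general exponents and mass transport was studied in~\cite{Agueh}. Composing a solution with the inverse of a model solution is a known device, used for instance in~\cite{BM}. The first identity in~\eqref{ET} below is that of L.~Erbe and M.~Tang~\cite{ET}, and (F2) is a weaker form of the condition $\Theta'\ge0$ of P.~Pucci and J.~Serrin~\cite{PS}. Lemma~\ref{Lem:sphere} extends~\cite[Lemma~4.3]{DELM}, and we use cut-off functions in the spirit of~\cite{CP,CMR1}.

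Section~\ref{Sec:SB} deals with existence and symmetry breaking. In Section~\ref{Sec:Strategy} we attach a diffusion exponent to a radial ground state, and we bound it in Section~\ref{Sec:m}. The main results are proved in Section~\ref{Sec:BE}, except for the control of the boundary terms, which is postponed to Section~\ref{Sec:Reg}.

\section{Existence and symmetry breaking}\label{Sec:SB}

In the variable $y=s\,\omega\in\R^d\setminus\{0\}$, the operator $\LL$ is uniformly elliptic. Its second and first order coefficients are smooth and homogeneous of degrees $0$ and $-1$ respectively. Local elliptic estimates, for which we refer to~\cite{GT}, are understood in this variable.

\begin{lemma}\label{Lem:basic}
Let $f$ be locally H\"older continuous on $[0,\infty)$, with $f(0)=0$, $f<0$ on $(0,1)$ and $f>0$ on $(1,\infty)$.
\begin{enumerate}
\item[(i)] Every ground state of~\eqref{Eq} tends to $0$ at infinity.
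\item[(ii)] A radial ground state $u$ is of class $C^1$ up to $s=0$, with $u'(0)=0$ and $u(0)>1$. There is an $s_+\in(0,\infty]$ such that $u'<0<u$ on $(0,s_+)$ and $u=0$ for $s\ge s_+$. Moreover $u'(s)\to0$ as $s\to s_+$.
\item[(iii)] If $f(u)=u^q-u^r$ and~\eqref{exponents} holds, every nontrivial nonnegative weak solution in $\HH$ is a ground state.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Take $|y_i|\to\infty$ such that $u(y_i)\to M:=\limsup_{s\to\infty}u<1$. A subsequence of $u(y_i+\cdot)$ converges in $C^2_{\rm loc}$ to a solution of $-\LL_\infty v=f(v)$, where $\LL_\infty$ is elliptic with constant coefficients. Since $v$ attains its maximum $M$ at the origin, $f(M)\ge0$, and so $M=0$.

(ii) The function $s^{n-1}u'$ has a limit at $s=0$, which is zero because $u$ is bounded and $n>2$. Hence $s^{n-1}u'(s)=-\int_0^sf(u)\,\sigma^{n-1}\,d\sigma$. The energy $E:=\frac12\,u'^2+F(u)$ satisfies $E'=-(n-1)\,u'^2/s$. As $u\to0$, its limit at infinity can only be $0$, so that $E(s)=(n-1)\int_s^\infty u'^2\,d\sigma/\sigma$. Therefore $\{u>0\}=\{E>0\}$ is an interval $[0,s_+)$, and $F(u(0))>0$ gives $u(0)>1$. We have $u'<0$ as long as $u\ge1$. At a first zero of $u'$ in $(0,s_+)$ we would thus have $E=F(u)<0$, which is impossible.

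(iii) We test the equation with $u\min\{u,M\}^{2\sigma}$, drop the term coming from $u^r$, use the critical inequality and let $M\to\infty$. This gives
\[
\Big(\int u^{2p_\star(1+\sigma)}\,d\mu\Big)^{1/p_\star}\le C\,(1+\sigma)\int u^{q+1+2\sigma}\,d\mu\quad\forall\,\sigma\ge0\,.
\]
Let $e_0:=2\,p_\star$ and $e_{i+1}:=p_\star\,(e_i+1-q)$. Then $p_\star^{-i}e_i\to2\,p_\star-n\,(q-1)/2$, which is positive by~\eqref{exponents}. The integrals $I_i:=\int u^{e_i}\,d\mu$ satisfy $I_{i+1}\le(C\,e_i\,I_i)^{p_\star}$. Hence $p_\star^{-i}\log I_i$ is bounded from above and $u$ is bounded. By elliptic regularity $u$ is of class $C^2$ for $s>0$ and uniformly Lipschitz for $s\ge1$. As it belongs to $\mathrm L^{q+1}(d\mu)$, it tends to $0$ at infinity.
\end{proof}

\begin{proposition}\label{Prop:SB}
Assume~\eqref{weights} and~\eqref{exponents}. Then~\eqref{CKN} has an extremal function and~\eqref{EL} has a radial ground state. If~\eqref{FS} fails, no extremal function is radial.
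\end{proposition}
\begin{proof}
Let us check that $\HH$ is compactly embedded in $\mathrm L^{q+1}(d\mu)$. Let $u$ range over a bounded subset of $\HH$. For $R$ large, we cover $\{s>R\}$ by unit balls $B$ with bounded overlap. On each of them the density $s^{n-d}$ of $\mu$ is comparable to a constant, and
\[
e_B:=\int_B\big(|\nabla u|^2+|u|^{r+1}\big)\,dy\le C\,R^{d-n}\,.
\]
Since $n>d$, Sobolev's inequality gives $\int_B|u|^{2p_\star}\,dy\le C\,e_B^{1+\varepsilon}$ with $1+\varepsilon=2\,p_\star/\max\{2,r+1\}>1$. Multiplying by the density and summing, we get $\int_{s>R}|u|^{2p_\star}\,d\mu\le C\,R^{-(n-d)\,\varepsilon}$. By H\"older's inequality the tails are uniformly small in $\mathrm L^{q+1}(d\mu)$. On $\{s<R\}$, compactness follows from Rellich's theorem on annuli and from the bound in $\mathrm L^{2p_\star}(d\mu)$.

An optimizing sequence for~\eqref{CKN} can be normalized so that both norms on the right-hand side equal $1$. The best constant is therefore attained by a nonnegative function, and so is the best constant among radial functions. After a dilation and a multiplication by a constant, both functions solve~\eqref{EL}. They are ground states by Lemma~\ref{Lem:basic}.

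Assume now that some extremal function is radial. Taking its absolute value and normalizing, we obtain an extremal radial ground state $u$. Let $h:=\eta(s)\,u'(s)\,\omega_1$ with $\eta\in C_c^\infty((0,s_+))$. The first variation of each of the three norms in the direction $h$ vanishes, because $\omega_1$ has zero average. The second order optimality condition thus reads
\[
0\le\int\big(|\D h|^2-f'(u)\,h^2\big)\,d\mu=\int\omega_1^2\,u'^2\left[\eta'^2+\Big(\frac{d-1}{\alpha^2}-(n-1)\Big)\frac{\eta^2}{s^2}\right]d\mu\,,
\]
where we have used $\LL u'+f'(u)\,u'=(n-1)\,u'/s^2$. We can let $\eta$ increase to $1$ in such a way that $\int u'^2\,\eta'^2\,d\mu\to0$. Indeed $u'=O(s)$ at the origin, $u'\in\mathrm L^2(d\mu)$, and $u'=O(s_+-s)$ if $s_+$ is finite. This proves~\eqref{FS1}.
\end{proof}

\section{The strategy: a radial ground state as a Barenblatt profile}\label{Sec:Strategy}

From now on we assume (F1)--(F3) and fix a radial ground state $u_\star$. By (F1), there is a $u_0\in(0,1)$ such that
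\begin{equation}\label{u0}
f'\le0\quad\mbox{on}\quad(0,u_0]\,,\qquad f'>0\quad\mbox{and}\quad f'+2\,u\,f''\ge0\quad\mbox{on}\quad(u_0,\infty)\,.
\end{equation}
In case (F3a), all ground states are positive by the strong maximum principle, and $s_+=\infty$.

Let us write $u_\star(s)=U(t)$ with $t=s^2/2$, and set $t_+:=s_+^2/2$ and $z:=-\,U'$. Then
\begin{equation}\label{ODE}
2\,t\,z'+n\,z=f(U)\,,\qquad z(t)=\frac12\int_0^1\sigma^{\frac n2-1}\,f\big(U(\sigma\,t)\big)\,d\sigma\,.
\end{equation}
Another ground state might take values larger than $u_\star(0)$, so we need $U$ for negative values of $t$ as well. By the contraction principle, the integral equation with the prescribed value of $U(0)$ has a unique local solution on each side of $t=0$. Differentiating it repeatedly shows that this solution is smooth across $t=0$. We continue it to the left up to a maximal time $t_-\in[-\infty,0)$. For $t<0$ we have $U>U(0)$ and $z\ge f(U(0))/n>0$, and $z$ is bounded as long as $U$ is. Hence $U\to\infty$ as $t\to t_-$, and
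\[
U:I:=(t_-,t_+)\to(0,\infty)
\]
is a smooth decreasing diffeomorphism. We set $t_1:=U^{-1}(1)$ and $t_0:=U^{-1}(u_0)$, so that $0<t_1<t_0$.

We also have $z'<0$ on $I$. For $t\le t_1$ this follows by differentiating the integral in~\eqref{ODE} and using~\eqref{u0}. For $t\ge t_1$ it follows from $2\,t\,z'=f(U)-n\,z<0$. Let us define on $I$ the positive functions
\begin{equation}\label{phi}
\phi:=\frac{F(U)+t\,z^2}{n-1}=\int_t^{t_+}z^2\,d\tau\,,\qquad k:=-\,\frac{z'}z\,,\qquad m:=\frac{\phi'^2}{\phi\,\phi''}=\frac{z^2}{2\,k\,\phi}\,.
\end{equation}
The two expressions of $\phi$ agree, because they have the same derivative by~\eqref{ODE} and the first one vanishes at $t_+$ by Lemma~\ref{Lem:basic}. To any ground state $u$ we associate, on $\Omega:=\{u>0\}$, the smooth functions
\begin{equation}\label{pressure}
\PP:=U^{-1}(u)\quad\mbox{and}\quad\xi:=\PP-\frac{s^2}2\,.
\end{equation}
We call $\PP$ the \emph{pressure}. The goal is to show that $\xi=0$.

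The following formal picture motivates these definitions and is not used in the proofs. Let $\varrho:=z(\PP)^2$ and define $\Phi$ by $\Phi(z^2)=\phi$. The nonlinear Fokker-Planck equation
\[
\dot\varrho=\LL\,\Phi(\varrho)+\dv_\mu\big(\varrho\,\D\tfrac{s^2}2\big)=-\dv_\mu(\varrho\,\D\xi)
\]
has a stationary state which corresponds to $u_\star$. Its free energy is $\mathcal F=-\int(\varrho\,\xi+\Phi(\varrho))\,d\mu$ and its Fisher information is $\mathcal I=\int\varrho\,|\D\xi|^2\,d\mu$. An integration by parts gives
\[
\tfrac12\,\mathcal I-\mathcal F=\int\big(\tfrac12\,|\D u|^2-F(u)\big)\,d\mu\,,
\]
which is the action of~\eqref{Eq}. The function $m=\varrho\,\Phi'/\Phi$ is the local \emph{diffusion exponent}. In the case of~\cite{DELM} it is the constant $(p+1)/(2\,p)$. For the action to decrease along the flow we need two bounds. The first one is McCann's condition $m\ge1-1/n$. The second one is an upper bound on $m$, which is needed to compensate for the negative curvature.

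\section{Bounds on the diffusion exponent}\label{Sec:m}

\begin{proposition}\label{Prop:m}
We have $1-\frac1n\le m\le\frac32$ on $I$, and $m(t_1)>1-\frac1n$. If $d=2$, then $m\le1$ on $I$.
\end{proposition}

The proof occupies the three steps of this section. Unless an argument is indicated, $f$, $F$, $\Theta$ and their derivatives are evaluated at $U(t)$.

\subsection{First step: the lower bound}

Let $G:=(n-1)\,f\,\phi-n\,z\,F$. Since $f=(n-2\,t\,k)\,z$ and $F=(n-1)\,\phi-t\,z^2$, we have
\[
G=2\,n\,t\,z\,k\,\phi\,\Big(m-1+\frac1n\Big)\,.
\]
We notice that $G(t_1)=-\,n\,z(t_1)\,F(1)>0$. It remains to prove that $t\,G\ge0$ for $t\ne t_1$; the bound at $t=0$ then follows by continuity. Let
\[
J:=|t|^{\frac n2}\,\frac G{n\,f}=|t|^{\frac n2}\Big(\frac{n-1}n\,\phi-z\,\frac Ff\Big)\,,\qquad\Pi:=J+|t|^{\frac n2}\,z\,\Theta=|t|^{\frac n2}\Big(\frac{n-1}n\,\phi-\frac{n-2}{2\,n}\,z\,U\Big)\,.
\]
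Unlike $J$, the functions $\Pi$ and $f\,\Theta=F-\frac{n-2}{2n}\,Uf$ are regular at $t_1$. From $(|t|^{n/2}z)'=|t|^{n/2}f/(2\,t)$ and~\eqref{phi} we get
\begin{equation}\label{ET}
J'=|t|^{\frac n2}\,z^2\,\Theta'\quad\mbox{and}\quad\Pi'=\frac{|t|^{\frac n2}}{2\,t}\,f\,\Theta\,.
\end{equation}
The function $t^{n/2}z$ decreases for $t>t_1$. If $t_+=\infty$, this gives
\begin{equation}\label{tail}
z=O\big(t^{-\frac n2}\big)\,,\quad U=O\big(t^{1-\frac n2}\big)\,,\quad\phi=O\big(t^{1-n}\big)\quad\mbox{as}\quad t\to\infty\,.
\end{equation}
By~\eqref{u0} we have $0\le F(u)/f(u)\le u$ on $(0,u_0]$. Thus $J$ and $\Pi$ tend to $0$ at $t_+$, whether $t_+$ is finite or not. Moreover $\Theta(0_+)=0$, so that $\Theta\ge0$ on $(0,1)$ by (F2).

On $(t_1,t_+)$ the function $J$ is nondecreasing by (F2), hence nonpositive. As $f<0$ there, we obtain $G\ge0$.

On $(t_-,t_1)$ we have $f>0$ and we must show that $t\,J\ge0$. By (F2) and because $\Theta(1_+)=-\infty$, the set $\{u>1:\Theta(u)>0\}$ is equal to $(u_2,\infty)$ for some $u_2\in(1,\infty]$. The function $f\,\Theta$ is nonpositive on $(0,u_2)$ and negative at $u=1$. Since $\Pi$ vanishes at $0$ and at $t_+$, this forces $u_2<U(0)$. Let $t_2:=U^{-1}(u_2)\in(0,t_1)$. On $[t_2,t_+)$ the function $\Pi$ is nonincreasing, hence nonnegative. It follows that $J=\Pi-t^{n/2}z\,\Theta\ge0$ on $[t_2,t_1)$. Finally, on $(t_-,t_2)$ the function $J$ is nondecreasing by (F2), and $J(0)=0$. The lower bound is proved.

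\subsection{Second step: the upper bound in any dimension}

We shall use three times the following observation.

\begin{lemma}\label{Lem:ODE}
Let $\lambda$, $a$, $b$, $e$ be smooth functions on $[0,t_+)$ such that $\lambda>0$, $b>0$, $a(0)>0$ and
\[
2\,t\,\lambda''+a\,\lambda'=b\,(\lambda-e)\,.
\]
If $e_+$ is nonincreasing on a connected component $(\tau_1,\tau_2)$ of $\{t>0:\lambda'>0\}$, then $\tau_2=t_+$.
\end{lemma}
\begin{proof}
The function $K(t):=\lambda'(t)\exp\int_{t_1}^t\frac{a(\tau)}{2\,\tau}\,d\tau$ is positive on $(\tau_1,\tau_2)$ and tends to $0$ at $\tau_1$, also when $\tau_1=0$. Its derivative has the sign of $\lambda-e$. Hence $\lambda>e_+$ at some point of $(\tau_1,\tau_2)$, and by monotonicity at all subsequent points of this interval. So $K$ cannot return to $0$ at $\tau_2$.
\end{proof}

We claim that $z$ is convex on $I$. On $[t_0,t_+)$, by~\eqref{u0} and~\eqref{ODE}, we have
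\[
2\,t\,z''=-\,(n+2)\,z'-f'\,z>0\,.
\]
Consequently, whenever $z$ is convex on $[t,t_+)$, the function $|z'|$ is nonincreasing and not constant there, so that
\begin{equation}\label{strict}
z(t)^2=2\int_t^{t_+}z\,|z'|\,d\tau<2\,U(t)\,|z'(t)|\,.
\end{equation}
Let $V:=\sqrt U$ and $\lambda:=-\,V'>0$. Then $2\,U\,|z'|-z^2=-\,4\,V^3\lambda'$, and~\eqref{strict} means that $\lambda'(t)<0$. This holds in particular on $[t_0,t_+)$. Equation~\eqref{ODE} reads $V\,(2\,t\,\lambda'+n\,\lambda)-2\,t\,\lambda^2=f/2$, and a differentiation gives
\[
2\,t\,\lambda''+\Big(n+2-\frac{6\,t\,\lambda}V\Big)\lambda'=\frac{(n+2)\,\lambda}V\,\Big(\lambda-\frac{\sqrt U\,f'}{n+2}\Big)\,.
\]
By (F1) and Lemma~\ref{Lem:ODE}, a component of $\{t>0:\lambda'>0\}$ would reach $t_+$. Hence there is none, and
\[
t_*:=\inf\big\{t\in I:\lambda'\le0\mbox{ on }[t,t_+)\big\}\le0\,.
\]
On $(t_*,t_0)$ we deduce from~\eqref{u0} that
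\[
(f\circ U)''=f''z^2+f'\,|z'|\ge f'\,\Big(|z'|-\frac{z^2}{2\,U}\Big)\ge0\,.
\]
Differentiating twice the integral in~\eqref{ODE}, we find that $z''\ge0$ on $(t_*,t_0)$, hence on $(t_*,t_+)$. If $t_*>t_-$, then~\eqref{strict} gives $\lambda'(t_*)<0$, in contradiction with the definition of $t_*$. The claim follows. It implies that
\[
z^3=3\int_t^{t_+}z^2\,|z'|\,d\tau\le3\,|z'|\,\phi\,,
\]
which is the bound $m\le3/2$.

\subsection{Third step: the upper bound in dimension two}

Let $d=2$. Then (F3a) holds and $t_+=\infty$. It is enough to prove that $k$ is nonincreasing on $I$, because then $z^2=2\int_t^\infty k\,z^2\,d\tau\le2\,k\,\phi$. Let $j:=z/U$, so that $j'=j\,(j-k)$. By~\eqref{ODE}, the Riccati equation
\begin{equation}\label{Riccati}
2\,t\,\lambda'=2\,t\,\lambda^2-\nu\,\lambda+c(t)
\end{equation}
holds with $(\lambda,\nu,c)=(j,\,n,\,f/U)$ and with $(\lambda,\nu,c)=(k,\,n+2,\,f')$. In both cases $c$ is bounded on $[0,\infty)$. Hence $\lambda$ cannot be nondecreasing near infinity: it would satisfy $\lambda'\ge\lambda^2/2$ for large $t$ and blow up in finite time.

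\smallskip\noindent\emph{Positive values of $t$.} Differentiating~\eqref{Riccati}, we get
\[
2\,t\,\lambda''+(\nu+2-4\,t\,\lambda)\,\lambda'=2\,\lambda\,(\lambda-e)\quad\mbox{with}\quad e:=-\,\frac{c'}{2\,\lambda}\,.
\]
If $\lambda=j$, then $2\,e=g(U)$, where
\[
g(u):=f'(u)-\frac{f(u)}u=\frac1u\int_0^u\sigma\,f''(\sigma)\,d\sigma\le\big(u\,f''(u)\big)_+
\]
by (F3a). Since $u\,g'=u\,f''-g$, we have $g'\ge0$ wherever $g>0$. Thus $e_+$ is nonincreasing in $t$, and Lemma~\ref{Lem:ODE} shows that $j'\le0$ on $[0,\infty)$. If $\lambda=k$, then $2\,e=Uf''\,j/k$. By (F3a) and the monotonicity of $j$, the function $e_+$ is nonincreasing on any interval on which $k$ increases. Lemma~\ref{Lem:ODE} now shows that $k'\le0$ on $[0,\infty)$.

\smallskip\noindent\emph{Negative values of $t$.} This time let $t_*:=\inf\{t\in I:j'\le0\mbox{ on }[t,\infty)\}\le0$. Since $f'(0)\le0<f'(1)$, (F3a) implies that $f''>0$ on $[1,\infty)$. With $c=f'(U)$, the function $-\,c'=Uf''\,j$ is therefore nonincreasing on $(t_*,0]$. For $t$ in this interval and $\ell>0$,
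\[
Q(t,\ell):=2\,t\,\ell^2-(n+2)\,\ell+c(t)
\]
is convex in $t$ and strictly decreasing in $\ell$, and $2\,t\,k'=Q(t,k)$. As $Q(0,k(0))=0$ and $\partial_tQ(0,k(0))=(n+4)\,k'(0)\le0$, we have
\begin{equation}\label{Q}
Q(t,k(0))\ge0\quad\forall\,t\in(t_*,0]\,.
\end{equation}
Suppose that $(\tau_1,\tau_2)$ is a component of $\{k'>0\}\cap(t_*,0)$ and let $\ell:=k(\tau_2)$, so that $Q(\tau_2,\ell)=0$. Then $Q(\cdot,\ell)\ge0$ on $(\tau_1,\tau_2)$. If $\tau_2=0$, this is~\eqref{Q}. If $\tau_2<0$, then~\eqref{Q} gives $\ell\ge k(0)$, hence $Q(0,\ell)\le0=Q(\tau_2,\ell)$, and we use the convexity in $t$. On $(\tau_1,\tau_2)$ we have $k<\ell$, and so $2\,t\,k'>Q(t,\ell)\ge0$. This contradicts $t<0<k'$.

Thus $k$ is nonincreasing on $(t_*,\infty)$, and we have seen that it is not constant. If $t_*>t_-$, then $z(t_*)=\int_{t_*}^\infty k\,z\,d\tau<k(t_*)\,U(t_*)$. This means that $j'(t_*)<0$, in contradiction with the definition of $t_*$. Hence $t_*=t_-$, and Proposition~\ref{Prop:m} is proved.\qed

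\section{The Bakry-Emery computation with a variable exponent}\label{Sec:BE}

In this section and the next one we assume~\eqref{FS1}. Let $u$ be any ground state, with $\PP$ and $\xi$ as in~\eqref{pressure}. The functions $z$, $k$, $m$, $\phi$, $\phi'$ and $\phi''$ are now evaluated at $\PP$, and all integrals are restricted to~$\Omega$. In case (F3b) the set $\Omega$ has a free boundary. It does not contribute to the integrations by parts, as we shall check in Proposition~\ref{Prop:b}.

\subsection{First step: a divergence identity}

Let us define
\[
\chi:=m-1+\frac1n\,,\qquad\mathcal R[\xi]:=\frac12\,\LL|\D\xi|^2-\D\xi\cdot\D\LL\xi-\frac1n\,(\LL\xi)^2\,,
\]
and the vector field
\[
Y:=\phi\,\Big(\frac12\,\D|\D\xi|^2+(m-1)\,\LL\xi\,\D\xi\Big)\,.
\]
By Proposition~\ref{Prop:m} we have $0\le\chi\le1$. Although $m$ is not constant, its derivative does not appear in the next formula.

\begin{lemma}\label{Lem:div}
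In $\Omega$ we have $\dv_\mu Y=\phi\,\big(\mathcal R[\xi]+\chi\,(\LL\xi)^2\big)$.
\end{lemma}
\begin{proof}
By~\eqref{Eq} and~\eqref{ODE}, $z\,\LL\PP+z'\,|\D\PP|^2=n\,z+2\,\PP\,z'$. Since $\LL(s^2/2)=n$, this is
\begin{equation}\label{xi}
\LL\xi=k\,W\quad\mbox{with}\quad W:=|\D\PP|^2-2\,\PP\,.
\end{equation}
Hence $m\,\phi\,\LL\xi=\frac12\,z^2\,W$ and
\[
Y=\phi\,\big(\tfrac12\,\D|\D\xi|^2-\LL\xi\,\D\xi\big)+\tfrac12\,z^2\,W\,\D\xi\,.
\]
Using $\phi'=-\,z^2$ and $(z^2)'=-\,2\,k\,z^2$, we obtain
\[
\dv_\mu Y=\phi\,\big(\mathcal R[\xi]+\chi\,(\LL\xi)^2\big)+z^2\,(\LL\xi-k\,W)\,\D\PP\cdot\D\xi+\frac{z^2}2\,\big(\D W\cdot\D\xi-\D\PP\cdot\D|\D\xi|^2\big)\,.
\]
The second term vanishes by~\eqref{xi}. Next, $\D$ is the gradient for the cone metric $ds^2+\alpha^2s^2\,d\omega^2$, and the Hessian of $s^2/2$ for this metric is the metric itself. Both $\D W\cdot\D\xi$ and $\D\PP\cdot\D|\D\xi|^2$ are therefore equal to $2\,\mathrm{Hess}\,\xi\,(\D\PP,\D\xi)$, and the third term vanishes too.
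\end{proof}

\subsection{Second step: an inequality on spheres}

The pointwise decomposition of~\cite[Lemma~5.1]{DEL} and~\cite[Lemma~4.2]{DELM} holds for any function of class $C^3$. In our normalization it states that
\begin{equation}\label{R}
\mathcal R[\xi]=\frac n{n-1}\,A^2+2\,|B|^2+\frac{\mathsf S[\xi]}{\alpha^4s^4}\quad\mbox{with}\quad A:=\partial_s^2\xi-\frac{\LL\xi}n\,,\quad B:=\partial_s\Big(\frac{\No\xi}{\alpha\,s}\Big)\,,
\end{equation}
and
\[
\mathsf S[\xi]:=\tfrac12\,\Do|\No\xi|^2-\No\xi\cdot\No\Do\xi-\tfrac1{n-1}\,(\Do\xi)^2-(n-2)\,\alpha^2\,|\No\xi|^2\,.
\]
Only angular derivatives occur in the last expression, so that $\mathsf S[\xi]=\mathsf S[\PP]$.

\begin{lemma}\label{Lem:sphere}
There is a constant $c_0=c_0(n,d)>0$ such that, for every $s>0$,
\[
\int_{\Sph^{d-1}}\phi\,\mathsf S[\PP]\,d\omega\ge c_0\int_{\Sph^{d-1}}\phi\,h^2\,d\omega\quad\mbox{with}\quad h:=\frac{\phi'}\phi\,|\No\PP|^2\,.
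\]
\end{lemma}
\begin{proof}
Let $N:=d-1$ and $\delta:=\frac1{d-1}-\frac1{n-1}\in(0,1/N)$. We denote by $\mathrm L$ the trace free part of the Hessian $\No^2\PP$ on $\Sph^N$. By Bochner's formula and~\eqref{FS1},
\begin{equation}\label{S}
\mathsf S[\PP]\ge\|\mathrm L\|^2+\delta\,\big((\Do\PP)^2-N\,|\No\PP|^2\big)\,.
\end{equation}
We also note that $\phi''\,|\No\PP|^4=\phi\,h^2/m$ by~\eqref{phi}.

Assume that $d=2$ and let $\theta$ be the angle on $\Sph^1$. In this case $u$ is positive. The function $X:=\sqrt\phi\;\PP_\theta$ is the derivative of a periodic function, so that $\int X_\theta^2\,d\theta\ge\int X^2\,d\theta$. Expanding $X_\theta^2$ and using $\int\phi'\,\PP_\theta^2\,\PP_{\theta\theta}\,d\theta=-\frac13\int\phi''\,\PP_\theta^4\,d\theta$, we get
\[
\int_{\Sph^1}\phi\,\big(\PP_{\theta\theta}^2-\PP_\theta^2\big)\,d\theta\ge\int_{\Sph^1}\Big(\frac1{3\,m}-\frac14\Big)\,\phi\,h^2\,d\theta\,.
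\]
Since $m\le1$, we can take $c_0=\delta/12$.

Assume that $d\ge3$. Let $\ell:=\frac{\phi'}\phi\,\mathrm L(\No\PP,\No\PP)$. As $\mathrm L$ is trace free, $\ell^2\le\frac{N-1}N\,\|\mathrm L\|^2\,h^2$. The tangential fields
\[
V_1:=\phi\,\big(\Do\PP\,\No\PP-\No^2\PP\,\No\PP\big)\quad\mbox{and}\quad V_2:=\phi'\,|\No\PP|^2\,\No\PP
\]
satisfy
\begin{align*}
\dv_\omega V_1&=\phi\,\Big(\tfrac{N-1}N\,\big((\Do\PP)^2-N\,|\No\PP|^2+h\,\Do\PP\big)-\|\mathrm L\|^2-\ell\Big)\,,\\
\dv_\omega V_2&=\phi\,\Big(\tfrac1m\,h^2+\tfrac{N+2}N\,h\,\Do\PP+2\,\ell\Big)\,.
\end{align*}
Integrating $\frac N{N-1}\dv_\omega V_1-\frac N{N+2}\dv_\omega V_2$ on the sphere, we find that
\[
\int\phi\,\big((\Do\PP)^2-N\,|\No\PP|^2\big)\,d\omega=\int\phi\,\Big(\frac{N\,\|\mathrm L\|^2}{N-1}+\frac{3\,N^2\,\ell}{(N-1)\,(N+2)}+\frac{N\,h^2}{(N+2)\,m}\Big)\,d\omega\,.
\]
We insert this into~\eqref{S}, use $1\ge\delta\,N$ and complete the square:
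\begin{align*}
\int\phi\,\mathsf S[\PP]\,d\omega&\ge\delta\int\phi\left[\frac{N^2}{N-1}\,\Big(\|\mathrm L\|^2+\frac{3\,\ell}{N+2}\Big)+\frac{N\,h^2}{(N+2)\,m}\right]d\omega\\
&\ge\frac{\delta\,N}{N+2}\int\Big(\frac1m-\frac9{4\,(N+2)}\Big)\,\phi\,h^2\,d\omega\,.
\end{align*}
Since $m\le3/2$ and $N\ge2$, the last parenthesis is at least $\frac23-\frac9{16}>0$.
\end{proof}

\subsection{Third step: proof of the main results}

\begin{proof}[Proof of Theorem~\ref{Thm:General}]
Let us consider the nonnegative function
\[
\mathcal K:=\phi\,\Big(A^2+|B|^2+\chi\,(\LL\xi)^2+\frac{c_0\,h^2}{\alpha^4s^4}\Big)\,.
\]
The radial component of $Y$ is
\[
Y_s=\phi\,\Big((A+\chi\,\LL\xi)\,\partial_s\xi+B\cdot\frac{\No\xi}{\alpha\,s}\Big)\,.
\]
As $0\le\chi\le1$, it satisfies $Y_s^2\le2\,\phi\,|\D\xi|^2\,\mathcal K$. Let $\eta\in C_c^\infty((0,\infty))$ be a function of $s$. By Lemma~\ref{Lem:div},~\eqref{R} and Lemma~\ref{Lem:sphere},
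\[
\int\eta^2\,\mathcal K\,d\mu\le\int\eta^2\dv_\mu Y\,d\mu=-\,2\int\eta\,\eta'\,Y_s\,d\mu\,.
\]
These integrals are finite, and the Cauchy-Schwarz inequality gives
\[
\int\eta^2\,\mathcal K\,d\mu\le8\int\eta'^2\,\phi\,|\D\xi|^2\,d\mu\,.
\]
We choose $\eta$ supported in $[\varepsilon,2R]$ and equal to $1$ on $[2\varepsilon,R]$, with $|\eta'|\le C/s$. By Proposition~\ref{Prop:b} below, the right-hand side tends to $0$ as $\varepsilon\to0$ and $R\to\infty$. Hence $\mathcal K=0$ in $\Omega$.

From $h=0$ we learn that $\No u=0$ in $\Omega$, and this also holds where $u=0$. Thus $u$ is radial. By Lemma~\ref{Lem:basic}, it is positive exactly on an interval starting at $s=0$, and it takes the value $1$. Now $A=0$ means that $\partial_s^2\xi=\partial_s\xi/s$, so that $\xi=c_1+c_2\,s^2$. Where $u=1$ we have $\chi>0$ by Proposition~\ref{Prop:m}, hence $\LL\xi=0$, and so $c_2=0$. Then~\eqref{xi} becomes $0=-\,2\,k\,c_1$. We conclude that $u=u_\star$ in $\Omega$. By continuity the two functions have the same positivity interval, and $u=u_\star$ everywhere.
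\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Main} and Corollary~\ref{Cor:Main}]
For $f(u)=u^q-u^r$ we have
\[
\sqrt u\,f'(u)=u^{q-\frac12}\,\big(q-r\,u^{r-q}\big)\,,\qquad u\,f''(u)=u^{q-1}\,\big(q\,(q-1)-r\,(r-1)\,u^{r-q}\big)\,.
\]
Hence (F1) holds if $q\ge1/2$, (F3a) holds if $r\ge1$, and (F3b) holds if $r<1$ and $d\ge3$. Moreover
\[
\frac{\Theta(u)}u=\frac1{q+1}-\frac1{2\,p_\star}+\Big(\frac1{r+1}-\frac1{q+1}\Big)\,\frac1{1-u^{q-r}}
\]
is positive and increasing on $(0,1)$, and increasing on $(1,\infty)$. This gives (F2). Theorem~\ref{Thm:Main} now follows from Proposition~\ref{Prop:SB} and Theorem~\ref{Thm:General}.

If~\eqref{FS} holds and $w$ is extremal, so is $|w|$, and therefore $|w|=c\,w_\star(\lambda\,\cdot)$ for some $c$, $\lambda>0$. On the connected set where this function is positive, $w/|w|$ is locally in $H^1$ and takes the values $\pm1$, so that it is constant. The remaining assertions of the corollary follow from Proposition~\ref{Prop:SB} and the invariances of~\eqref{CKN}.
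\end{proof}

\section{Regularity, decay and free boundary estimates}\label{Sec:Reg}

We are left with the two facts that were admitted in Section~\ref{Sec:BE}.

\begin{proposition}\label{Prop:b}
Under the assumptions of Theorem~\ref{Thm:General}, let $u$ be a ground state.
\begin{enumerate}
\item[(i)] In case {\rm(F3b)}, the fields $Y$, $V_1$, $V_2$ and their divergences are bounded on the intersection of $\Omega$ with any annulus $\{1/R\le s\le R\}$. The boundary of $\Omega$ does not contribute to the divergence theorem, either for $Y$ in $\{s>0\}$ or for $V_1$ and $V_2$ on a sphere.
\item[(ii)] In all cases, $R^{-2}\int_{R<s<2R}\phi\,|\D\xi|^2\,d\mu$ tends to $0$ as $R\to0$ and as $R\to\infty$.
\end{enumerate}
\end{proposition}

\begin{proof}
We write $a\asymp b$ if $a/b$ stays between two positive constants.

\smallskip\noindent\emph{Step 1: the free boundary.} Assume (F3b) and consider first the profile as $U\to0$. By~\eqref{phi}, $t\,z^2=(n-1)\,\phi+|F(U)|\ge c\,U^{1+r}$. Hence $-\,(U^{(1-r)/2})'\ge c'/\sqrt t$, and $t_+$ is finite. Since $z$ decreases, we also have $\phi\le z\,U$, so that $t\,z^2\le(n-1)\,z\,U+C\,U^{1+r}$. Together with $d\phi/dU=z$ and $2\,t\,k=n-f(U)/z$, this shows that
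\begin{equation}\label{edge}
z\asymp U^{\frac{1+r}2}\,,\quad\phi\asymp U^{\frac{3+r}2}\,,\quad k\asymp U^{\frac{r-1}2}\quad\mbox{as}\quad U\to0\,.
\end{equation}

Next we claim that, on a given annulus,
\begin{equation}\label{gradient}
|\nabla u|\le C\,u^{\frac{1+r}2}\quad\mbox{and}\quad|\nabla^2u|\le C\,u^r\quad\mbox{in}\quad\Omega\,.
\end{equation}
Let $\rho:=u^{(1-r)/2}$ and fix $R_0>0$ small compared with the inner radius. It is enough to consider a point $y$ such that $0<\rho(y)<R_0$. Let $M(\tau):=\tau^{-2/(1-r)}\sup_{B_\tau(y)}u$. Since $u\ge0$ and $|\LL u|\le C\,u^r$, Harnack's inequality with a right-hand side gives
\[
\sup_{B_\tau(y)}u\le C\,\Big(u(y)+\tau^2\sup_{B_{2\tau}(y)}u^r\Big)\,,\quad\mbox{hence}\quad M(\tau)\le C\,\big(1+M(2\tau)^r\big)\quad\mbox{if}\quad\rho(y)\le\tau\le R_0\,.
\]
As $r<1$ and $M$ is uniformly bounded on $[R_0,2R_0]$, an iteration yields $M(\rho(y))\le C$. The function $u(y+\rho(y)\,\cdot)/u(y)$ is thus bounded on the unit ball, where it solves a uniformly elliptic equation with a bounded right-hand side. It is bounded in $C^1(B_{1/2})$, hence larger than $1/2$ on a ball of fixed radius. On that ball the right-hand side is uniformly Lipschitz, and Schauder's estimates give a bound in $C^2$. This proves~\eqref{gradient}.

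We have $\nabla\PP=-\,\nabla u/z$ and $\nabla^2\PP=-\,\nabla^2u/z+k\,\nabla\PP\otimes\nabla\PP$. From~\eqref{edge} and~\eqref{gradient} we deduce that
\[
|\nabla\PP|+|\nabla\rho|\le C\,,\qquad|\nabla^2\PP|+\frac{|\phi'|}\phi\le\frac C\rho\,,\qquad\phi\le C\,\rho^3\,.
\]
Therefore $Y$, $V_1$ and $V_2$ are $O(\rho^2)$. By the formulae of Section~\ref{Sec:BE} and Bochner's formula, their divergences involve at most two derivatives of $\PP$ and are $O(\rho)$. Let us multiply the fields by $\psi(\rho/\varepsilon)$, where $\psi$ is smooth, vanishes on $[0,1]$ and equals $1$ on $[2,\infty)$. The additional term in each divergence is uniformly $O(\varepsilon)$, and (i) follows as $\varepsilon\to0$.

\smallskip\noindent\emph{Step 2: the origin.} For the proof of (ii) we rely on
\begin{equation}\label{split}
\phi\,|\D\xi|^2\le2\,\frac\phi{z^2}\,|\D u|^2+2\,s^2\,\phi\,.
\end{equation}
Let $\bar u(s)$ be the average of $u(s,\cdot)$. Both $\bar u$ and $\LL\bar u$ are bounded, so that $\bar u'=O(s)$ as in Lemma~\ref{Lem:basic}, and $\bar u$ has a limit $\bar u(0)$. Let $\zeta(s):=\|u(s,\cdot)-\bar u(s)\|_{\mathrm L^2(\Sph^{d-1})}$. We multiply the bounded function $\LL(u-\bar u)$ by $u-\bar u$ and integrate on the sphere. The Poincar\'e inequality and~\eqref{FS1} give
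\[
\zeta''+\frac{n-1}s\,\zeta'-\frac{n-1}{s^2}\,\zeta\ge-\,C\quad\mbox{wherever}\quad\zeta>0\,.
\]
The operator on the left annihilates $s$ and $s^{1-n}$, and maps $s^2$ to $n+1$. By the maximum principle, there is a constant $b$ such that $\zeta\le b\,(2\,s-s^2)+\varepsilon\,s^{1-n}$ on $(0,1)$ for every $\varepsilon>0$. Thus $\zeta=O(s)$. Interior estimates for $(u(R\,\cdot)-\bar u(0))/R$ on a fixed annulus then show that
\[
|u-\bar u(0)|\le C\,s\quad\mbox{and}\quad|\D u|\le C\quad\mbox{near}\quad s=0\,.
\]
In case (F3a) we have $\bar u(0)>0$. Otherwise $|\LL\bar u|\le C\,\bar u$ would give $\sup_{(0,s)}\bar u\le C\,s^2\sup_{(0,s)}\bar u$, in contradiction with $u>0$. So $\PP$ stays in a compact subset of $I$, and $\phi$ and $\phi/z^2$ are bounded near the origin. In case (F3b) they are bounded by~\eqref{edge}. By~\eqref{split}, the quantity in (ii) is $O(R^{n-2})$ as $R\to0$.

\smallskip\noindent\emph{Step 3: infinity.} Let $s_0:=\sqrt{2\,t_0}$, so that $u_\star(s_0)=u_0$. By Lemma~\ref{Lem:basic} there is a $\lambda\in(0,1)$ such that $u\le u_0$ for $s\ge s_0/\lambda$. In this region $v:=u_\star(\lambda\,s)$ satisfies $-\,\LL v=\lambda^2f(v)\ge f(v)$, and $v\ge u$ on its boundary. Since $f$ is nonincreasing on $[0,u_0]$ and both functions vanish at infinity, the maximum principle gives $u\le u_\star(\lambda\,s)$. In case (F3b), $u$ has bounded support and we are done.

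In case (F3a), we choose $\Lambda>1$ such that $u_\star(\Lambda\,s)\le u$ on $\{s=s_0/\lambda\}$. The function $u_\star(\Lambda\,s)$ is a subsolution, and the same comparison gives
\[
\tfrac12\,\lambda^2s^2\le\PP\le\tfrac12\,\Lambda^2s^2\quad\mbox{if}\quad s\ge s_0/\lambda\,.
\]
The lower bound and~\eqref{tail} imply that $u\le C\,s^{2-n}$ and $\phi\le C\,s^{2-2n}$. On $I$ we have
\[
\Big(\frac\phi{z^2}\Big)'=\frac1m-1\le\frac1{n-1}
\]
by Proposition~\ref{Prop:m}, so that the upper bound implies $\phi/z^2\le C\,s^2$. Finally $\LL u\ge0$ for large $s$, and Caccioppoli's inequality gives
\[
\int_{R<s<2R}|\D u|^2\,d\mu\le\frac C{R^2}\int_{R/2<s<4R}u^2\,d\mu\le C\,R^{2-n}\,.
\]
By~\eqref{split}, the quantity in (ii) is $O(R^{2-n})$ as $R\to\infty$. Since $n>2$, the proof is complete.
\end{proof}

\end{document}
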